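\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\WW}{\mathbb W}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\wto}{\rightsquigarrow}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title{\bfseries Root-$n$ Weak Limits of Maximum Likelihood Estimation\\
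in Overspecified Mixture Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximum likelihood estimator $\widehat G_n$ of a mixing measure
$G_*$ with $p$ atoms when up to $k>p$ components are fitted. Le, Pham, Rinaldo
and Ho found the limit law of $n^{1/4}W_2(\widehat G_n,G_*)$ for finite $k$
under second-order strong identifiability. Their limit allows a spare component
either to split a true atom or to vanish at another location. We extend their
theorem to the nonparametric estimator, $k=\infty$, and prove that under
third-order identifiability splitting has probability zero. Each true atom is
then estimated by a single fitted atom at rate $n^{-1/2}$, the weights and
locations have a joint weak limit, and $\sqrt n\,W_r^r(\widehat G_n,G_*)$
converges in law for every $r\ge1$. In particular, the exact rate in $W_1$ is
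$n^{-1/2}$. On a polytope the number of fitted atoms converges in law, which
answers a question of Han, Shen and Wu. The same conclusions hold for every
finite $k$ in univariate Gaussian mixtures with unknown means and variances,
which are not strongly identifiable, when the permitted variances are less than
twice the largest true variance. Counterexamples show that the root-$n$ rate
can fail under second-order identifiability alone, and that it can fail for
Gaussian mixtures with unknown scales in dimension three.
\end{abstract}

\section{Introduction}

Let $\{f_\theta:\theta\in\Theta\}$ be a family of densities, and write
$p_G=\int f_\theta\,dG(\theta)$. We observe an independent sample
$X_1,\dots,X_n$ from $p_{G_*}$, where
$G_*=\sum_{i=1}^p\pi_i^*\delta_{\theta_i^*}$. Since $p$ is seldom known, the
likelihood is often maximized over mixing measures with at most $k>p$ atoms, or
over all mixing measures.

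The spare components can change the density by $n^{-1/2}$ in two ways. They can
split a true atom into pieces at distance of order $n^{-1/4}$, or they can sit
elsewhere with weights of order $n^{-1/2}$. Both mechanisms give an error of
order $n^{-1/4}$ in the Wasserstein distance $W_2$, but only the first slows
the estimation of the true locations. We show that, for a broad class of
kernels, the global maximum likelihood estimator (MLE) asymptotically uses only
the second.

\subsection{Related literature}

The fourth-root rate in strongly identifiable overspecified mixtures goes back
to \citet{Chen}, and was developed in Wasserstein distance by \citet{Nguyen} and
\citet{HNa}. \citet{HK} determined the local minimax rates and showed that
suitably designed estimators attain the pointwise rate $n^{-1/2}$. Limits of
the likelihood ratio were obtained by \citet{DG}, \citet{Gassiat} and
\citet{LS}.

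The closest work is that of \citet{LPRH}. For finite $k$ they describe the
tangent set of the model, show that the scaled density error converges to the
maximizer of a Gaussian criterion over that set, and deduce the limit of
$\sqrt n\,W_2^2(\widehat G_n,G_*)$. We adopt their route from densities to
transportation costs. Their theorem does not say which part of the tangent set
is selected, and it bounds $W_1$ only by $O_P(n^{-1/4})$. In Bayesian inference
the choice between emptying and merging components depends on the prior
\citep{RM}. \citet{PLH} find the corresponding weak limits for variational
estimators; at the critical prior, with one true atom, they find that a pure
local split is selected with probability zero.

For the nonparametric MLE with Gaussian or Poisson kernels and finitely
supported $G_*$, \citet{ZV} prove a parametric density rate and a Wasserstein
rate $n^{-1/4}$. \citet{Jiang} bounds the support size of a randomly reweighted
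Gaussian version. \citet{HSW} prove that the ordinary Gaussian estimator on a
cube has $O_P(1)$ atoms when $G_*$ is finitely supported, and ask whether the
number of atoms converges in distribution.

Gaussian mixtures with unknown variances are not strongly identifiable.
\citet{HNb} expressed their rates through a polynomial system, whose order was
determined by \citet{ZZ}. The resulting bound is
$W_{2M}=O_P\{(\log n/n)^{1/(4M)}\}$, where $M=k-p+1$, and for $M\ge4$ it
requires the fitted weights to be bounded below. \citet{KS} treat the
likelihood ratio with one spare component. \citet{LPRH} leave the weak limit of
the estimator in this model open.

\subsection{Contributions}

Theorem~\ref{thm:second} extends the main theorem of \citet{LPRH} to all
$k\le\infty$ and all Wasserstein orders $r\ge2$. Our main result,
Theorem~\ref{thm:main}, adds one order of identifiability and obtains the weak
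limit of the fitted weights and locations themselves. It covers every $r\ge1$,
improves the $W_1$ rate from $n^{-1/4}$ to the exact order $n^{-1/2}$, and
identifies the limit law asked for by \citet{HSW}. The added hypothesis is
automatic for smooth location families, and it cannot be dropped in general
(Proposition~\ref{prop:sharp}).

Theorem~\ref{thm:scale} gives the same conclusions for univariate Gaussian
location--scale mixtures of any finite fitted order, under a restriction on the
largest variance and with no lower bound on the weights.
Proposition~\ref{prop:three} shows that this does not extend to all dimensions.

The central argument is a count of equations. The limiting direction satisfies
as many stationarity equations as it has parameters. If it splits a true atom,
then one component can be moved away from that atom in either of two opposite
directions, at no cost in the component budget. This yields one more equation,
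and an overdetermined Gaussian system almost surely has no solution. For
$k=\infty$ we first use Stein's identity to show that there are only finitely
many parameters.

\subsection{Organization of the article}

Section~\ref{sec:model} gives the assumptions. Section~\ref{sec:geometry}
identifies the direction selected by the likelihood, and
Section~\ref{sec:limits} states the limit theorems. Section~\ref{sec:scale}
treats unknown scales, and Section~\ref{sec:discussion} lists what remains
open. The proofs are in the appendices.

\section{Notation and preliminaries}\label{sec:model}

\subsection{Mixing measures and likelihood}

The set $\Theta\subset\RR^d$ is compact and convex. The true weights are
positive, and the true support $S_*=\{\theta_1^*,\dots,\theta_p^*\}$ consists
of $p$ distinct interior points. Fix a Borel partition $V_1,\dots,V_p$ of
$\Theta$ by nearest true atom. For $p<k\le\infty$, let $\cO_k$ be the set of
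probability measures on $\Theta$ with at most $k$ support points; $\cO_\infty$
contains all probability measures. Let $\widehat G_n$ be any measurable
maximizer of $\ell_n(G)=\sum_{j\le n}\log p_G(X_j)$ over $\cO_k$.

Write $p_*=p_{G_*}$ and $P_*$ for the true density and law, and
$\langle\cdot,\cdot\rangle_*$, $\|\cdot\|_*$ for the inner product and norm of
$L^2(P_*)$. Let $P_n$ be the empirical measure, $\GG_n=\sqrt n(P_n-P_*)$, and
\[
g_\theta=\frac{f_\theta}{p_*},\qquad h_G=\frac{p_G-p_*}{p_*},\qquad
\widehat h_n=\sqrt n\,h_{\widehat G_n},\qquad
D_n(\theta)=\sqrt n\Big(P_n\frac{f_\theta}{p_{\widehat G_n}}-1\Big).
\]
Derivatives are taken in $\theta$, and $\partial_u$ is the derivative along
$u$. The distance $W_r$ uses the Euclidean metric, and $\wto$ denotes
convergence in law.

Let $\cN(\theta)$ be the outward normal cone of $\Theta$ at $\theta$. We call
$\theta$ a \emph{contact point} of a function $D$ if $D(\theta)=0$ and
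$\nabla D(\theta)\in\cN(\theta)$. Every support point of $\widehat G_n$ is a
contact point of $D_n$. For finite $k$ this follows by varying the weight and
location of one atom. For $k=\infty$ it follows from $D_n\le0$ and
$\int D_n\,d\widehat G_n=0$ \citep{Lindsay}.

\subsection{Assumptions}

\begin{assumption}[Smoothness]\label{ass:smooth}
For almost every $x$, the map $\theta\mapsto f_\theta(x)$ is positive on
$\Theta$ and $C^3$ near $\Theta$. There is $F\in L^2(P_*)$ with
$|\partial^\kappa g_\theta|\le F$ for all $\theta\in\Theta$ and
$|\kappa|\le3$.
\end{assumption}

A \emph{functional of order $s$} is a map
$\Lambda\psi=\sum_{|\kappa|\le s}\int\partial^\kappa\psi\,d\sigma_\kappa$,
where the $\sigma_\kappa$ are finite signed measures on $\Theta$. The
\emph{size} of this representation is $\sum_\kappa|\sigma_\kappa|(\Theta)$. We
write $\Lambda g$ for the function of $x$ obtained by applying $\Lambda$ to
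$\theta\mapsto g_\theta(x)$.

\begin{assumption}[Identifiability of order $s$, written $(\mathrm I_s)$]
If $k<\infty$, the functions $\partial^\kappa f_\xi$, with $|\kappa|\le s$ and
$\xi$ ranging over any $2k$ distinct points of $\Theta$, are linearly
independent. If $k=\infty$, the only functional of order $s$ with
$\Lambda g=0$ is $\Lambda=0$.
\end{assumption}

For finite $k$, Assumption~\ref{ass:smooth} and $(\mathrm I_2)$ follow from the
hypotheses of \citet{LPRH}. We do not need their Glivenko--Cantelli condition
on the log-likelihood.

\subsection{Representative examples}

Every location family $f_\theta(x)=f(x-\theta)$ on $\RR^d$ that satisfies
Assumption~\ref{ass:smooth} satisfies $(\mathrm I_3)$ for all $k\le\infty$.
Indeed, if $\Lambda g=0$, Fourier transformation shows that
$t\mapsto\Lambda(e^{it^\top\theta})$ vanishes near $t=0$. Hence $\Lambda$
annihilates polynomials, and so is zero. This covers Gaussian kernels with
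known covariance. Poisson kernels on a compact interval in $(0,\infty)$ also
qualify, since there $\Lambda g=0$ means that $\Lambda$ annihilates
$e^{-\theta}$ times every polynomial. In both examples $F(x)=Ke^{K\|x\|}$ is
an envelope for a large constant $K$.

\section{Likelihood geometry and the selected direction}\label{sec:geometry}

\subsection{The tangent set}

Let $\cR_k$ be the cone of \emph{regular directions}
\begin{equation}\label{eq:regular}
h=\sum_{i=1}^p\big(\alpha_ig_{\theta_i^*}+\beta_i^\top\nabla g_{\theta_i^*}\big)
+\int g_\theta\,d\nu(\theta),\qquad \nu=\sum_{j=1}^qc_j\delta_{\eta_j}.
\end{equation}
Here $\alpha_i\in\RR$, $\beta_i\in\RR^d$, $c_j>0$, the $\eta_j$ are distinct
points of $\Theta\setminus S_*$, and $q$ is finite with $0\le q\le k-p$. Let
$\cC_k$ be the closure of $\cR_k$ in $L^2(P_*)$, and put
$\cT_k=\{h\in\cC_k:P_*h=0\}$. Since $\sum_i\pi_i^*g_{\theta_i^*}=1$, the cone
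$\cR_k$ is invariant under adding constants. Thus $\cC_k=\cT_k\oplus\RR$, and
$\cR_k\cap\cT_k$ is dense in $\cT_k$. Each $h\in\cR_k\cap\cT_k$ is the limit of
$h_{G_t}/t$ as $t\downarrow0$, where
\begin{equation}\label{eq:path}
G_t=\sum_i(\pi_i^*+t\alpha_i)\,\delta_{\theta_i^*+t\beta_i/\pi_i^*}+t\nu\in\cO_k .
\end{equation}
We say that $(G_m,t_m)$ \emph{attains} $h$ if $G_m\in\cO_k$, $t_m\downarrow0$
and $h_{G_m}/t_m\to h$ in $L^2(P_*)$. By a diagonal argument, every element of
$\cT_k$ is attained.

For finite $k$, the next proposition and the limit of $\widehat h_n$ in
Proposition~\ref{prop:density} are due to \citet{LPRH}. We give proofs that
also cover $k=\infty$.

\begin{proposition}[Attainable directions]\label{prop:tangent}
Suppose Assumption~\ref{ass:smooth} and $(\mathrm I_2)$ hold, and let
$(G_m,t_m)$ attain $h$. Then $h\in\cT_k$, and $G_m/t_m$ converges vaguely on
$\Theta\setminus S_*$ to a measure $\nu$ that depends only on $h$. If
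$q=|\supp\nu|$ is finite, as it always is when $k<\infty$, then
\begin{equation}\label{eq:general}
h=\sum_i\Big\{\alpha_ig_{\theta_i^*}+\beta_i^\top\nabla g_{\theta_i^*}
+\tfrac12\tr(C_i\nabla^2g_{\theta_i^*})\Big\}+\int g_\theta\,d\nu,
\quad C_i\succeq0,\quad q+\sum_i\rank C_i\le k-p,
\end{equation}
with unique coefficients. For all sufficiently small closed balls $B_i$
centered at $\theta_i^*$,
\begin{equation}\label{eq:moments}
\frac1{t_m}\Big(G_m(B_i)-\pi_i^*,\ \int_{B_i}(\theta-\theta_i^*)\,dG_m,\
\int_{B_i}(\theta-\theta_i^*)^{\otimes2}\,dG_m\Big)\to(\alpha_i,\beta_i,C_i).
\end{equation}
Conversely, every function of the form \eqref{eq:general} belongs to $\cC_k$.
\end{proposition}

\subsection{The Gaussian limit}

Let $\WW$ be an isonormal Gaussian process on $L^2(P_*)$, in the version fixed
in Appendix~\ref{app:prelim}. Define
\begin{equation}\label{eq:H}
Q(h)=\WW(h)-\tfrac12\|h\|_*^2,\qquad
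H=\operatorname*{arg\,max}_{h\in\cT_k}Q(h),\qquad
D(\theta)=\WW(g_\theta-1)-\langle H,g_\theta\rangle_* .
\end{equation}

\begin{proposition}[Density limit]\label{prop:density}
Under Assumption~\ref{ass:smooth} and $(\mathrm I_2)$, the maximizer $H$ exists
and is unique almost surely, and $(\widehat h_n,D_n)\wto(H,D)$ in
$L^2(P_*)\times C^2(\Theta)$.
\end{proposition}

From now on, $\alpha,\beta,C,\nu$ and $q$ in the statement of a theorem refer
to $H$. The matrices $C_i$ record splitting.

\begin{theorem}[Finite support and absence of splitting]\label{thm:select}
Let $p<k\le\infty$ and suppose Assumption~\ref{ass:smooth} holds.
\begin{enumerate}
\item[(i)] Under $(\mathrm I_2)$, $\EE q<\infty$.
\item[(ii)] Under $(\mathrm I_3)$, almost surely $C_1=\dots=C_p=0$, the contact
points of $D$ are exactly the points of $S_*\cup\supp\nu$, and every
$\nabla^2D(\theta_i^*)$ is nonsingular.
\item[(iii)] If in addition $\Theta$ is a polytope, then almost surely, at each
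$\eta\in\supp\nu$, the gradient $\nabla D(\eta)$ lies in the relative interior
of $\cN(\eta)$, and the restriction of $D$ to the smallest face containing
$\eta$ has nonsingular Hessian at $\eta$.
\end{enumerate}
\end{theorem}

The results of this section are proved in Appendix~\ref{app:geometry}.

\subsection{Example: one true and two fitted Gaussian components}

Take $f_\theta$ to be the $N(\theta,1)$ density, $G_*=\delta_0$ and $k=2$. Put
\[
s_\eta(x)=\frac{e^{\eta x-\eta^2/2}-1-\eta x}{(e^{\eta^2}-1-\eta^2)^{1/2}} .
\]
In the limit, the spare atom goes to the maximizer of $\eta\mapsto\WW(s_\eta)$
if the maximum is positive, and is unused otherwise. The curve $s_\eta$ extends
smoothly through $\eta=0$, where it equals the splitting direction
$(x^2-1)/\sqrt2$ and has derivative proportional to $x^3-3x$. Splitting
therefore requires $\WW(x^3-3x)=0$, an event of probability zero.

\section{Weak convergence of the parameters and the Wasserstein error}
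\label{sec:limits}

\subsection{The transportation functional}

For $r\ge1$ and $y\in\RR^p$, put
$y^c(\theta)=\min_i\{y_i+\|\theta-\theta_i^*\|^r\}$, and define
\begin{equation}\label{eq:M}
\mathfrak M_r(\alpha,\nu)=\max\Big\{\sum_i\alpha_iy_i+\int y^c\,d\nu:\
y_i-y_j\le\|\theta_i^*-\theta_j^*\|^r\text{ for all }i,j\Big\}.
\end{equation}
The maximum is finite because $\sum_i\alpha_i+\nu(\Theta)=P_*H=0$. For $r=2$
this is the dual of the linear program of \citet{LPRH}, and the case $r=2$,
$k<\infty$ of the following result is their main theorem.

\begin{theorem}[Second-order identifiable kernels]\label{thm:second}
Let $p<k\le\infty$ and $2\le r<\infty$. Under Assumption~\ref{ass:smooth} and
$(\mathrm I_2)$,
\[
\big(\widehat h_n,\sqrt n\,W_r^r(\widehat G_n,G_*)\big)\wto
\Big(H,\ \mathfrak M_r(\alpha,\nu)+\mathbf 1_{\{r=2\}}\sum_i\tr C_i\Big).
\]
\end{theorem}

\subsection{Joint weak convergence and the root-$n$ law}

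Let $\widehat\theta_i$ be a heaviest atom of $\widehat G_n$ in $V_i$, and let
$\widehat\pi_i$ be its weight. If $V_i$ contains no atom, use $\theta_i^*$ with
weight zero. Define the measure $\widehat\nu_n$ by
\[
\widehat G_n=\sum_{i=1}^p\widehat\pi_i\,\delta_{\widehat\theta_i}
+n^{-1/2}\,\widehat\nu_n .
\]
Finite measures carry the weak topology. Compact sets carry the Hausdorff
topology, in which the empty set is isolated.

\begin{theorem}[Weak limit of the estimator]\label{thm:main}
Let $p<k\le\infty$. Under Assumption~\ref{ass:smooth} and $(\mathrm I_3)$, the
following limits hold jointly with each other and with $\widehat h_n\wto H$.
\begin{enumerate}
\item[(i)] For $i=1,\dots,p$,
\[
\sqrt n(\widehat\pi_i-\pi_i^*)\wto\alpha_i,\quad
\sqrt n(\widehat\theta_i-\theta_i^*)\wto\beta_i/\pi_i^*,\quad
\widehat\nu_n\wto\nu,\quad \supp\widehat\nu_n\wto\supp\nu .
\]
Almost surely, $\supp\nu$ is finite and disjoint from $S_*$.
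\item[(ii)] For every $1\le r<\infty$,
\[
\sqrt n\,W_r^r(\widehat G_n,G_*)\wto
\Omega_r:=\mathfrak M_r(\alpha,\nu)+\mathbf 1_{\{r=1\}}\sum_i\|\beta_i\|,
\]
and $0<\Omega_1<\infty$ almost surely.
\item[(iii)] If $\Theta$ is a polytope, then $|\supp\widehat G_n|\wto p+q$.
\end{enumerate}
\end{theorem}

For $r<2$ the cost is not determined by the density direction. A split at
distance $n^{-1/3}$, for example, does not affect the limit of $\widehat h_n$
but would dominate $W_1$. We exclude such splits through the convergence of
$D_n$ and the nonsingularity of $\nabla^2D(\theta_i^*)$. The theorem concerns a
fixed $G_*$, so it is compatible with the local minimax bounds of \citet{HK}.

\begin{proposition}[Second order does not suffice]\label{prop:sharp}
There are an analytic kernel with $d=1$ and a point mass $G_*$ such that, for
every $2\le k\le\infty$, Assumption~\ref{ass:smooth} and $(\mathrm I_2)$ hold
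but $\sqrt n\,W_r^r(\widehat G_n,G_*)$ is not tight for any $1\le r<2$.
\end{proposition}

These three results are proved in Appendix~\ref{app:limits}.

\subsection{Bootstrap inference}

The bootstrap argument of \citet{LPRH} now applies on the root-$n$ scale.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, let $\widehat G_m^*$ be the MLE
computed from $m$ independent draws from $p_{\widehat G_n}$. If $m\to\infty$
and $m/n\to0$, the conditional law of
$\sqrt m\,W_1(\widehat G_m^*,\widehat G_n)$ converges weakly, in probability,
to the law of $\Omega_1$.
\end{corollary}

\begin{proof}
The $\chi^2$ divergence of the law of the bootstrap sample from
$P_*^{\otimes m}$ is $(1+\|\widehat h_n\|_*^2/n)^m-1=o_P(1)$. Replacing the
center $\widehat G_n$ by $G_*$ changes the statistic by at most
$\sqrt m\,W_1(\widehat G_n,G_*)=o_P(1)$. Apply Theorem~\ref{thm:main} with
sample size $m$.
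\end{proof}

\section{Gaussian mixtures with unknown component scales}\label{sec:scale}

Let $f_\theta$ be the univariate $N(\mu,v)$ density, with $\theta=(\mu,v)$ and
$\theta_i^*=(\mu_i^*,v_i^*)$. The heat equation
$\partial_vf=\frac12\partial_\mu^2f$ violates $(\mathrm I_2)$. We assume
\begin{equation}\label{eq:variance}
p<k<\infty,\qquad \Theta\subset\RR\times\big(0,\,2\max_iv_i^*\big).
\end{equation}
This guarantees Assumption~\ref{ass:smooth}, which fails as soon as $\Theta$
contains a variance greater than $2\max_iv_i^*$. The sets $\cR_k,\cC_k,\cT_k$
and the maximizer $H$ are defined as before.

\begin{proposition}[Location--scale tangent set]\label{prop:scale}
Under \eqref{eq:variance}, $\cC_k$ consists exactly of the functions
\begin{equation}\label{eq:scaleform}
\sum_{i=1}^p\sum_{l=0}^{2M_i}\gamma_{il}\,\partial_\mu^lg_{\theta_i^*}
+\int g_\theta\,d\nu,\qquad \gamma_{il}\in\RR,\quad M_i\ge1,\quad
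q+\sum_iM_i\le k,
\end{equation}
with integers $M_i$ and with $\nu$ as in \eqref{eq:regular}. The attainable
directions are exactly the elements of $\cT_k$, and the conclusions of
Proposition~\ref{prop:density} hold.
\end{proposition}

A cluster of $M$ components can thus imitate derivatives up to order $2M$,
which accounts for the slow rates in the literature. The likelihood almost
surely selects no such cluster.

\begin{theorem}[Location--scale weak limit]\label{thm:scale}
Under \eqref{eq:variance}, almost surely $H$ has the regular form
\eqref{eq:regular} with $q=k-p$. Conclusions (i) and (ii) of
Theorem~\ref{thm:main} hold, and $\widehat G_n$ has exactly $k$ atoms with
probability tending to one.
\end{theorem}

In particular, the MLE recovers every true weight, mean and variance at rate
$n^{-1/2}$, whatever the value of $k$. The analogous statement in higher
dimensions is false.

\begin{proposition}[Failure in dimension three]\label{prop:three}
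Let $f_{(\mu,v)}$ be the $N(\mu,vI_3)$ density,
$\Theta\subset\RR^3\times(0,2)$, $G_*=\delta_{(0,1)}$ and $k=4$. Then
$\sqrt n\,W_1(\widehat G_n,G_*)$ is not tight.
\end{proposition}

The proofs are in Appendix~\ref{app:scale}.

\section{Discussion}\label{sec:discussion}

In the models of Theorems~\ref{thm:main} and~\ref{thm:scale}, the slow rate in
$W_r$ for $r>1$ comes from moving a mass of order $n^{-1/2}$ over a distance of
order one. The true parameters are themselves estimated at the parametric rate.
This depends on allowing arbitrarily small weights and on maximizing the
likelihood exactly. We prove convergence in law, and make no claim about
expected loss or the speed of convergence to the limit.

Three cases remain open for Gaussian kernels: variances beyond the range
\eqref{eq:variance}, unrestricted covariance matrices in dimension at least
two, and the limit law in the setting of Proposition~\ref{prop:three}.

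\appendix

\section{Background and preliminary results}\label{app:prelim}

\subsection{Empirical processes and the density limit}

Fix $s\ge2$ such that the derivatives of $g_\theta$ up to order $s+1$ have a
common envelope $F\in L^2(P_*)$. We take $s=2$ except in
Appendix~\ref{app:scale}. Let $\cK$ be the set of functions $\Lambda g$ with
$\Lambda$ of order $s$ and size at most one. It is symmetric, convex and
compact in $L^2(P_*)$, contains $1$, and has envelope $F$. The letter $K$
denotes finite constants.

The class $\{\partial^\kappa g_\theta:|\kappa|\le s,\ \theta\in\Theta\}$ is
Lipschitz in $\theta$ with a square-integrable constant, so it is Donsker. Hence
so is $\cK$, whose elements are pointwise and $L^2$ limits from the symmetric
convex hull of that class \citep[Theorems 2.7.11, 2.10.2 and 2.10.3]{VW}.
Products of two elements of $\cK$ form a Glivenko--Cantelli class. Indeed, by
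bilinearity it suffices to consider
$\partial^\kappa g_\theta\,\partial^{\kappa'}g_{\theta'}$, which is continuous
in a compact parameter and bounded by $F^2$.

Linearity passes to the weak limit of $\GG_n$. We may therefore take $\WW$ to
be linear on the span of $\cK$ and continuous on each multiple of $\cK$, with
$\GG_n\wto\GG:=\WW-\WW(1)P_*$ in $\ell^\infty(\cK)$. Difference quotients of
$g_\theta$ and $\nabla g_\theta$ lie in a multiple of $\cK$, so
$\theta\mapsto\WW(g_\theta)$ is $C^2$ and can be differentiated twice inside
$\WW$.

\begin{lemma}\label{lem:density}
The conclusions of Proposition~\ref{prop:density} hold whenever
\begin{enumerate}
\item[(G1)] there is $K$ such that $h_G\in K\|h_G\|_*\,\cK$ for all
$G\in\cO_k$, and
\item[(G2)] every attainable direction belongs to $\cT_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1: The limit problem.}
By (G1) and \eqref{eq:path}, bounded subsets of $\cT_k$ lie in multiples of
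$\cK$. Thus $Q$ is continuous on $\cT_k$, closed balls of $\cT_k$ are compact,
and
\begin{equation}\label{eq:Gamma}
\Gamma:=\sup\{|\WW(h)|:h\in\cT_k,\ \|h\|_*\le1\}<\infty .
\end{equation}
Since $Q(h)\le\Gamma\|h\|_*-\|h\|_*^2/2$, a maximizer exists. It is almost
surely unique, because a continuous Gaussian process with nondegenerate
increments on a $\sigma$-compact metric space almost surely has at most one
maximizer \citep[Lemma 2.6]{KP}.

\step{Step 2: Localization.}
We use the inequality of \citet{Gassiat}. If $\widehat h_n\ne0$, put
$u=\widehat h_n/\|\widehat h_n\|_*$. From $\log(1+x)\le x-(x^-)^2/2$ and
$\ell_n(\widehat G_n)\ge\ell_n(G_*)$ we get
\[
\|\widehat h_n\|_*\,(P_nu^-)^2\le\|\widehat h_n\|_*\,P_n(u^-)^2\le2\,\GG_nu .
\]
On the compact set $\{u\in K\cK:P_*u=0,\ \|u\|_*=1\}$, the continuous function
$P_*u^-$ has a positive minimum. The functions $u^-$ form a Donsker class
\citep[Theorem 2.10.6]{VW}, so $P_nu^-\to P_*u^-$ uniformly. Hence
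$\|\widehat h_n\|_*=O_P(1)$, and by (G1) $\widehat h_n$ lies in an $O_P(1)$
multiple of $\cK$.

\step{Step 3: Comparison of likelihoods.}
We have $\max_{j\le n}F(X_j)=o_P(\sqrt n)$. Expanding the logarithm gives
\[
\ell_n(G)-\ell_n(G_*)=\GG_nh-\tfrac12\|h\|_*^2+o_P(1),\qquad h=\sqrt n\,h_G,
\]
uniformly for $h$ in any fixed multiple of $\cK$. Let $(\GG,H')$ be a
subsequential weak limit of $(\GG_n,\widehat h_n)$. Then $Q(H')\ge Q(h)$ almost
surely, whenever $h$ is the limit of a deterministic sequence $\sqrt n\,h_{G_n}$
with $G_n\in\cO_k$ that stays in a multiple of $\cK$. By \eqref{eq:path}, this
applies to a countable dense subset of $\cT_k$. By (G2) and compactness,
$H'\in\cT_k$. Hence $H'=H$, and $(\GG_n,\widehat h_n)\wto(\GG,H)$.

\step{Step 4: The function $D_n$.}
Differentiate the identity
\[
D_n(\theta)=\GG_ng_\theta-P_n\frac{g_\theta\widehat h_n}{1+n^{-1/2}\widehat h_n}.
\]
The denominator is $1+o_P(1)$ uniformly over the sample. Consequently
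$\partial^\kappa D_n(\theta)=\GG_n\partial^\kappa g_\theta
-\langle\widehat h_n,\partial^\kappa g_\theta\rangle_*+o_P(1)$, uniformly in
$\theta$ and $|\kappa|\le2$. The joint limit follows.
\end{proof}

\subsection{Counting stationarity equations}

The next lemma is a version of Bulinskaya's lemma; see \citet{AW}.

\begin{lemma}\label{lem:count}
Let $U$ be a smooth manifold of dimension $m$, and let $m'>m$. Let
$\varphi_1,\dots,\varphi_{m'}:U\to L^2(P_*)$ and $b:U\to\RR^{m'}$ be locally
Lipschitz, with $\varphi_1(z),\dots,\varphi_{m'}(z)$ linearly independent for
every $z$. Then a continuous version of
$Y(z)=(\WW(\varphi_a(z)))_{a\le m'}-b(z)$ almost surely has no zero.
\end{lemma}

\begin{proof}
It suffices to consider a compact cube in a chart. There the densities of
$Y(z)$ are uniformly bounded. By Kolmogorov's criterion, $Y$ is almost surely
H\"older of some order $\gamma\in(m/m',1)$. If its H\"older constant is at most
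$K$ and it has a zero, then $\|Y\|\le K\varepsilon^\gamma$ at one of the
$O(\varepsilon^{-m})$ points of an $\varepsilon$-net. This has probability
$O(\varepsilon^{\gamma m'-m})$. Let $\varepsilon\to0$ and then $K\to\infty$.
\end{proof}

To apply the lemma, put $\widetilde H=H+\WW(1)$, which maximizes $Q$ over
$\cC_k$, and let $L(v)=\WW(v)-\langle\widetilde H,v\rangle_*$. Then
$D(\theta)=L(g_\theta)$, and
\begin{equation}\label{eq:opt}
L(v)\le\tfrac12\|v\|_*^2\qquad\text{whenever }\widetilde H+v\in\cC_k .
\end{equation}
We shall describe $\widetilde H$ by finitely many unknowns $z$. Equations that
prescribe the values $L(\varphi_a(z))$ then take the form $Y(z)=0$.

Suppose that $\widetilde H$ has the form \eqref{eq:general} or
\eqref{eq:scaleform}. Varying $c_j$ and $\eta_j$ in \eqref{eq:opt} shows that
each atom $\eta_j$ of $\nu$ is a contact point of $D$. Put
$x_j=\eta_j+\nabla D(\eta_j)$. Then $\eta_j=\Pi x_j$, where $\Pi$ is the metric
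projection onto $\Theta$, a Lipschitz map. Each atom, whether interior or on
the boundary, thus contributes $d+1$ unknowns $(c_j,x_j)$ and $d+1$ equations
\begin{equation}\label{eq:block}
L(g_{\Pi x_j})=0,\qquad L(\nabla g_{\Pi x_j})=x_j-\Pi x_j .
\end{equation}
We always restrict the unknowns to the open set on which the points $\Pi x_j$
are distinct and lie outside $S_*$.

\section{Proofs for Section~\ref{sec:geometry}}\label{app:geometry}

\begin{proof}[Proof of Propositions~\ref{prop:tangent} and~\ref{prop:density}]
We use the standard fact that a distribution of order two with finite support
is a linear combination of derivatives of order at most two at its support
points.

\step{Step 1: An inverse inequality.}
Put
\[
\Delta(G)=\sum_i\Big\{|G(V_i)-\pi_i^*|
+\Big\|\int_{V_i}(\theta-\theta_i^*)\,dG\Big\|
+\int_{V_i}\|\theta-\theta_i^*\|^2\,dG\Big\}.
\]
Taylor's formula with integral remainder represents $G-G_*$ as a functional of
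order two and size at most $K\Delta(G)$. So (G1) will follow from
$\Delta(G)\le K\|h_G\|_*$.

Suppose instead that $\|h_{G_m}\|_*/\Delta(G_m)\to0$. By weak compactness of
the representing measures, a subsequence of $(G_m-G_*)/\Delta(G_m)$ converges
on $C^2$ functions to a functional $\Lambda$ of order two with $\Lambda g=0$.
If $k<\infty$, we may assume that the atoms converge, so that $\Lambda$ is
supported on at most $k+p$ points. For every $k$, $(\mathrm I_2)$ now gives
$\Lambda=0$. The test function $\prod_i\|\theta-\theta_i^*\|^2$ is comparable on
$\Theta$ to the squared distance from $S_*$, so the second moments in
$\Delta(G_m)$ are $o(\Delta(G_m))$. Test functions with prescribed values and
gradients on $S_*$ then give the same bound for the other terms. This is a
contradiction.

\step{Step 2: Limits of attaining sequences.}
Let $(G_m,t_m)$ attain $h$. Then $\Delta(G_m)=O(t_m)$, so $G_m\to G_*$ and the
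functionals $(G_m-G_*)/t_m$ have bounded size. Every subsequential limit
$\Lambda$ satisfies $\Lambda g=h$. For finite $k$, it is supported on $S_*$ and
at most $k-p$ other points. By $(\mathrm I_2)$, $\Lambda$ is determined by $h$,
and the whole sequence converges.

Off $S_*$, $\Lambda$ is a positive distribution, hence a measure $\nu$, and
$\nu$ is the vague limit of $G_m/t_m$. If $\nu$ has finite support, then
$\Lambda-\nu$ has order two and is supported on $S_*$. This gives the expansion
in \eqref{eq:general}. Testing against quadratic polynomials times a cutoff
gives \eqref{eq:moments}. The covariance matrix of $G_m$ conditioned on $B_i$,
divided by $t_m$, tends to $C_i/\pi_i^*$. Thus $C_i\succeq0$, and $B_i$
eventually contains at least $1+\rank C_i$ support points. At least $q$ support
points lie outside the balls, which proves the rank constraint.

\step{Step 3: The converse.}
Write $C_i$ as a sum of $\rank C_i$ matrices $uu^\top$, and use
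\[
\tfrac12\partial_u^2g_{\theta_i^*}=\lim_{\tau\to0}\tau^{-2}
\big(g_{\theta_i^*+\tau u}-g_{\theta_i^*}-\tau\partial_ug_{\theta_i^*}\big).
\]
This shows that every function \eqref{eq:general} lies in $\cC_k$, which gives
(G2) for finite $k$. For $k=\infty$, approximation of $G$ by finitely supported
measures shows that every $h_G/t$ already lies in $\cT_\infty$.
Lemma~\ref{lem:density} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}(i)]
Only $k=\infty$ needs proof, and then $\cT_\infty$ is convex. The argument
adapts the degrees-of-freedom identity for projections onto cones \citep{MW}.
Call a finite-dimensional subspace $E$ \emph{free} if $H+v\in\cT_\infty$ for
all small $v\in E$.

\step{Step 1: Support points give free subspaces.}
Given $a$ support points of $\nu$ in $\Theta\setminus S_*$, choose continuous
functions $0\le\chi_j\le1$, $j\le a$, with disjoint supports that avoid $S_*$
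and with $\int\chi_j\,d\nu>0$. The functions
$v_j=\int\chi_j(\theta)(g_\theta-1)\,d\nu$ are linearly independent by
$(\mathrm I_2)$. Suppose $(G_m,t_m)$ attains $H$ and $|\varepsilon_j|<1$. The
probability measures proportional to $(1+\sum_j\varepsilon_j\chi_j)G_m$ attain
$H+\sum_j\varepsilon_jv_j$. Hence there is a free subspace of dimension $a$.

\step{Step 2: Free subspaces have bounded dimension.}
Let $(e_l)$ be an orthonormal basis of the closed span of $\cT_\infty$. Fix
$N$, and write $h^N=(\langle h,e_l\rangle_*)_{l\le N}$ and
$Z=(\WW(e_l))_{l\le N}$. The process $\WW'(h)=\WW(h)-Z^\top h^N$ is independent
of $Z$. Define
\[
J_N(z)=\max_{h\in\cT_\infty}\big\{z^\top h^N+\WW'(h)-\tfrac12\|h\|_*^2\big\},
\qquad z\in\RR^N .
\]
The criterion is strongly concave on a convex set, so its maximizer $h(z)$ is
$1$-Lipschitz in $z$. Therefore $J_N$ is convex with Lipschitz gradient
$h(z)^N$. Gaussian integration by parts, conditional on $\WW'$, gives
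\[
\EE\tr\nabla^2J_N(Z)=\EE\,Z^\top H^N .
\]
With $\Gamma$ as in \eqref{eq:Gamma}, we have
$Z^\top h^N=\EE\{\WW(h)\mid Z\}\le\|h\|_*\,\EE(\Gamma\mid Z)$ for all
$h\in\cT_\infty$. Also $\|H\|_*\le\Gamma$, since optimality along rays gives
$\WW(H)=\|H\|_*^2$. Thus $\EE\tr\nabla^2J_N(Z)\le\EE\Gamma^2$, which is finite
by Fernique's theorem.

Let $E$ be free, with orthogonal projection $\Pi_E$. By \eqref{eq:opt}, $L$
vanishes on $E$. For small $z$, put $\zeta=\sum_{l\le N}z_le_l$ and evaluate
the criterion at $H+\Pi_E\zeta$. This gives
\[
J_N(Z+z)\ge J_N(Z)+z^\top H^N+\tfrac12\|\Pi_E\zeta\|_*^2 .
\]
Almost surely $\nabla J_N$ is differentiable at $Z$ for every $N$. On that
event, for every free $E$,
\[
\tr\nabla^2J_N(Z)\ge\sum_{l\le N}\|\Pi_Ee_l\|_*^2\longrightarrow\dim E .
\]
By Step 1, $q\le\liminf_N\tr\nabla^2J_N(Z)$. Fatou's lemma yields
$\EE q\le\EE\Gamma^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}(ii) and (iii)]
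By part (i), $\widetilde H$ has the form \eqref{eq:general}, with the same
$C_i$ and $\nu$ as $H$. There are countably many possible values of $q$ and of
the ranks, so we fix them.

\step{Step 1: A square system.}
The unknowns are the coefficients of $g_{\theta_i^*}$ and
$\nabla g_{\theta_i^*}$, the pairs $(c_j,x_j)$, and the matrices $C_i$. Each
$C_i$ ranges over the manifold of positive semidefinite matrices of the given
rank. By \eqref{eq:opt}, the unknowns satisfy \eqref{eq:block} and
\[
L(g_{\theta_i^*})=0,\qquad L(\nabla g_{\theta_i^*})=0,\qquad
L\{\tr(A\nabla^2g_{\theta_i^*})\}=0,
\]
where $A$ runs through a smooth local basis of the tangent space at $C_i$.
There are as many equations as unknowns. In this system, and in each
enlargement below, the arguments of $L$ are linearly independent by
$(\mathrm I_3)$. They are locally Lipschitz in the unknowns by
Assumption~\ref{ass:smooth}.

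\step{Step 2: Splitting gives an extra equation.}
For $\|u\|\le1$ and small $\tau\ne0$, put
\[
w_\tau(u)=\tau^{-3}\big(g_{\theta_i^*+\tau u}-g_{\theta_i^*}
-\tau\partial_ug_{\theta_i^*}-\tfrac12\tau^2\partial_u^2g_{\theta_i^*}\big).
\]
The function $w_\tau(u)-\frac16\partial_u^3g_{\theta_i^*}$ vanishes at $u=0$.
By dominated convergence, its gradient in $u$ tends to zero in $L^2(P_*)$,
uniformly in $u$, as $\tau\to0$. Dudley's entropy bound therefore gives
\[
\EE\sup_{\|u\|\le1}\big|\WW(w_\tau(u))-\tfrac16\WW(\partial_u^3g_{\theta_i^*})\big|
\to0,
\]
where the second term is read as a cubic polynomial in $u$. Hence there is a
deterministic sequence $\tau_l\downarrow0$ such that, almost surely,
$L(w_{\pm\tau_l}(u))\to\frac16L(\partial_u^3g_{\theta_i^*})$ for all $u$.

Suppose $C_i\ne0$, say $(C_i)_{aa}>0$, and let $u$ be the unit vector along the
$a$th column of $C_i$. It depends smoothly on $C_i$. One step of the Cholesky
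factorization gives $\lambda>0$ such that $C_i-\lambda uu^\top$ is positive
semidefinite of rank $\rank C_i-1$. The function
$\widetilde H+\lambda\tau w_\tau(u)$ has this matrix in place of $C_i$, and has
one more atom, of weight $\lambda\tau^{-2}$. It therefore lies in $\cC_k$ for
both signs of $\tau$. Now \eqref{eq:opt} gives
$\tau L(w_\tau(u))\le K\tau^2$, and so
\[
L(\partial_u^3g_{\theta_i^*})=0 .
\]
This is one more equation with no new unknown. By Lemma~\ref{lem:count}, almost
surely every $C_i$ is zero.

\step{Step 3: Nondegeneracy.}
Return to the square system, now with all $C_i=0$. Each of the following events
makes it overdetermined, and so has probability zero by Lemma~\ref{lem:count}.

A contact point outside $S_*\cup\supp\nu$ adds the $d+1$ equations
\eqref{eq:block}, but only the $d$ unknowns $x$, since it carries no weight.

Let $\xi$ be a true atom and $\Phi=\Theta$. Alternatively, if $\Theta$ is a
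polytope, let $\xi=\eta_j$ and let $\Phi$ be the smallest face containing it;
there are finitely many faces. If the Hessian of $D|_\Phi$ is singular at
$\xi$, then some unit vector $u$ parallel to $\Phi$ satisfies
$L(\partial_u\partial_wg_\xi)=0$ for all $w$ parallel to $\Phi$. This adds
$\dim\Phi$ equations and $\dim\Phi-1$ unknowns.

Finally, let $\Theta$ be a polytope and let $\nabla D(\eta_j)$ lie in the
relative boundary of $\cN(\eta_j)$. That boundary is a finite union of cones of
dimension less than $d-\dim\Phi$. So $x_j$ lies in one of finitely many fixed
affine hyperplanes, which removes an unknown.
\end{proof}

\section{Proofs for Section~\ref{sec:limits}}\label{app:limits}

The following lemma extends the expansion of $W_2^2$ in \citet{LPRH} to every
order, by duality.

\begin{lemma}\label{lem:transport}
Let $\nu$ have finite support, and let the $B_i$ be disjoint closed balls
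centered at the $\theta_i^*$ that avoid $\supp\nu$. Suppose $t_m\downarrow0$,
$\{G_m(B_i)-\pi_i^*\}/t_m\to\alpha_i$, and $G_m/t_m\to\nu$ vaguely on
$\Theta\setminus S_*$. Then, for $r\ge1$,
\[
W_r^r(G_m,G_*)=T_m+t_m\mathfrak M_r(\alpha,\nu)+o(t_m),\qquad
T_m=\sum_i\int_{B_i}\|\theta-\theta_i^*\|^r\,dG_m .
\]
\end{lemma}

\begin{proof}
By Kantorovich duality, $W_r^r(G_m,G_*)$ is the maximum of
$\int y^c\,dG_m-\sum_i\pi_i^*y_i$ over $y\in\RR^p$. It is attained in
$[0,(\operatorname{diam}\Theta)^r]^p$. Let $\Psi(y)$ be the objective in
\eqref{eq:M}. Uniformly for bounded $y$,
\[
\int y^c\,dG_m-\sum_i\pi_i^*y_i
=\sum_i\int_{B_i}(y^c-y_i)\,dG_m+t_m\Psi(y)+o(t_m).
\]
The sum on the right is at most $T_m$. Since $G_m\to G_*$, any limit point $y$
of the maximizers satisfies $\sum_i\pi_i^*\{y^c(\theta_i^*)-y_i\}=0$. Each term
is nonpositive, hence zero, which says that $y$ is feasible in \eqref{eq:M}.
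This proves the upper bound.

For the lower bound, multiply a maximizer of \eqref{eq:M} by $1-\varepsilon$,
so that the constraints with $i\ne j$ are strict. Then
$y^c(\theta)-y_i=\|\theta-\theta_i^*\|^r$ near $\theta_i^*$, and the rest of
$B_i$ has mass $o(t_m)$. The sum on the right is therefore $T_m+o(t_m)$. Let
$\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:second} and~\ref{thm:main}]
Proposition~\ref{prop:density} and the inverse inequality give
$(\widehat G_n,\widehat h_n,D_n)\wto(G_*,H,D)$. By Skorokhod's representation
we may assume almost sure convergence. Fix an outcome for which the relevant
conclusions of Theorem~\ref{thm:select} also hold. Then
$(\widehat G_n,n^{-1/2})$ attains $H$, so \eqref{eq:moments} and
Lemma~\ref{lem:transport} apply.

\step{Step 1: Second order.}
For $r=2$, \eqref{eq:moments} gives $\sqrt n\,T_n\to\sum_i\tr C_i$. For $r>2$,
the part of $\sqrt n\,T_n$ within distance $\varepsilon$ of $S_*$ is
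$O(\varepsilon^{r-2})$, and the rest tends to zero. This proves
Theorem~\ref{thm:second}.

\step{Step 2: One fitted atom for each true atom.}
Assume $(\mathrm I_3)$. The matrix $\nabla^2D(\theta_i^*)$ is nonsingular and
$\nabla^2D_n\to\nabla^2D$ uniformly. So on a small ball
$B_i\subset\operatorname{int}\Theta$, the map $\nabla D_n$ is injective for all
large $n$. Every support point of $\widehat G_n$ in $B_i$ is a zero of
$\nabla D_n$, and $\widehat G_n(B_i)\to\pi_i^*$. Hence $B_i$ eventually
contains exactly one support point, which is $\widehat\theta_i$.

The first three limits in Theorem~\ref{thm:main}(i) now follow from
Proposition~\ref{prop:tangent}. Any limit of support points of $\widehat\nu_n$
is a contact point of $D$ outside $S_*$, and so belongs to $\supp\nu$.
Conversely, every point of $\supp\nu$ is such a limit because
$\widehat\nu_n\to\nu$. This proves (i).

We now have $T_n=\sum_i\widehat\pi_i\|\widehat\theta_i-\theta_i^*\|^r$, which
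gives the limit in (ii). Assumption~\ref{ass:smooth} implies
$\|h_G\|_*\le KW_1(G,G_*)$, so $\|H\|_*\le K\Omega_1$. Almost surely $H\ne0$,
because $\cT_k$ contains a line. Thus $\Omega_1>0$.

\step{Step 3: The number of atoms.}
Let $\Theta$ be a polytope, let $\eta\in\supp\nu$, and let $\Phi$ be the
smallest face containing $\eta$. At points of $\Theta\setminus\Phi$ near
$\eta$, the normal cone lies in the relative boundary of $\cN(\eta)$. By
Theorem~\ref{thm:select}(iii), $\nabla D_n$ avoids that boundary near $\eta$
for large $n$. So all nearby contact points of $D_n$ lie in the relative
interior of $\Phi$, and are critical points of $D_n|_\Phi$. As in Step 2, there
is at most one. Therefore $\widehat G_n$ eventually has exactly $p+q$ support
points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Give $[0,2\pi]$ the uniform probability measure, and put
$e_j(x)=\sqrt2\cos jx$. Let
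\[
f_\theta=1+\sum_{j\ge1,\ j\ne3}\theta^je_j,\qquad
\Theta=[-\tfrac13,\tfrac13],\qquad G_*=\delta_0 .
\]
Then $f_\theta\ge1-\sqrt2/2$ and Assumption~\ref{ass:smooth} holds. If
$\Lambda g=0$, then $\Lambda(\theta^j)=0$ for all $j\ne3$, so
$\Lambda\psi=c\,\psi'''(0)$ on polynomials. If $\Lambda$ has order two, this
forces $c=0$. Thus $(\mathrm I_2)$ holds for every $k$.

Let $Z_j=\WW(e_j)$. With positive probability, $Z_2>0$ and
$Z_4<-\sum_{j\ge5}3^{4-j}|Z_j|$. On this event $h_0=Z_1e_1+Z_2e_2$ has the form
\eqref{eq:general}, with $C_1=Z_2$ and $\nu=0$. The functional
$L_0=\WW-\langle h_0,\cdot\rangle_*$ vanishes at $e_1$ and $h_0$, and
$L_0(g_\theta-1)=\sum_{j\ge4}Z_j\theta^j\le0$. So $L_0\le0$ on $\cT_k$, and
$Q(h)-Q(h_0)=L_0(h)-\frac12\|h-h_0\|_*^2$ shows that $H=h_0$. In the Skorokhod
representation, \eqref{eq:moments} gives on this event
\[
\liminf_n\sqrt n\,W_r^r(\widehat G_n,G_*)\ge\varepsilon^{r-2}
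\lim_n\sqrt n\int_{|\theta|\le\varepsilon}\theta^2\,d\widehat G_n
=\varepsilon^{r-2}Z_2
\]
for every small $\varepsilon>0$. The left side is therefore infinite.
\end{proof}

\section{Proofs for Section~\ref{sec:scale}}\label{app:scale}

\subsection{Expansions in heat polynomials}

Assume \eqref{eq:variance}. Let $v_*=\max_iv_i^*$, and let $\bar v<2v_*$ be the
largest variance in $\Theta$. Each derivative of $g_\theta$ is bounded by
$K\exp\{K|x|+(1/v_*-1/\bar v)x^2/2\}$, which lies in $L^2(P_*)$. The functions
$\partial_\mu^lg_\theta$, for $l\ge0$ and $\theta\in\Theta$, are linearly
independent. Indeed, in a finite combination, the term with lexicographically
largest $(v,\mu,l)$ dominates as $x\to+\infty$.

For $z=(a,b)$ put $[z]=|a|+|b|^{1/2}$, and define polynomials $A_l$ by
$e^{at+bt^2/2}=\sum_lA_l(z)t^l$. Then $A_l(\tau a,\tau^2b)=\tau^lA_l(a,b)$ and
$A_l(x,-1)=\He_l(x)/l!$, where $\He_l$ is the probabilists' Hermite polynomial.
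The next lemma replaces a lower bound on the weights.

\begin{lemma}\label{lem:positive}
There are $N$ and $c>0$, depending only on $k$, with the following property.
Whenever $[z_1]=\dots=[z_k]=1$, some $l\in\{1,\dots,N\}$ satisfies
$A_l(z_j)\ge c$ for all $j$.
\end{lemma}

\begin{proof}
By compactness it suffices to find, for each tuple, one $l\ge1$ with all
$A_l(z_j)>0$. If $b_j\ge0$, then $l!A_l(z_j)$ is the $l$th moment of
$N(a_j,b_j)$, which is positive for even $l$. If $b_j<0$, then $A_l(z_j)$ has
the sign of $\He_l(x_j)$, where $x_j=a_j/\sqrt{-b_j}$. For multiples $l$ of
four, $\He_l(0)>0$, and as $l\to\infty$
\[
\He_l(x)/\He_l(0)=e^{x^2/4}\cos\big(x\sqrt{l+1/2}\big)+o(1)
\]
for fixed $x$ \citep[Section 8.22]{Szego}. Dirichlet's approximation theorem
gives arbitrarily large $\omega$ with $\cos(\omega x_j)>1/2$ for all these $j$.
The gaps between consecutive values of $\sqrt{l+1/2}$ tend to zero, so a
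suitable $l$ exists.
\end{proof}

Enlarge $N$ so that $N\ge2k+3$, define $\cK$ with $s=2N+2$, and write
$e_{il}=\partial_\mu^lg_{\theta_i^*}$. By the heat equation, differentiation
along $z$ acts as $a\partial_\mu+\frac b2\partial_\mu^2$. Taylor's formula of
order $N$ along a segment gives
\begin{equation}\label{eq:taylor}
g_{\theta_i^*+z}-\sum_{l\le N}A_l(z)e_{il}\in K[z]^{N+1}\cK,\qquad
\theta_i^*+z\in\Theta,
\end{equation}
because every coefficient of $\partial_\mu^l$ in the expansion and its
remainder is $O([z]^l)$.

The next lemma exchanges the two highest derivatives at a true atom for one
nearby atom.

\begin{lemma}\label{lem:release}
Let $\ell$ be odd with $3\le\ell\le2k-1$, let $\gamma\in\RR$ and let
$\gamma'\ne0$. For all small $\tau\ne0$ of either sign there are $c_\tau>0$ and
$z_\tau\ne0$, with $z_\tau\to0$, such that
\[
c_\tau g_{\theta_i^*+z_\tau}\equiv\gamma e_{i\ell}+\gamma'e_{i,\ell+1}
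+\tau w+\tau^2R_\tau
\quad\text{modulo }\operatorname{span}(e_{i0},\dots,e_{i,\ell-1}).
\]
Here $R_\tau$ stays in a multiple of $\cK$. The function $w$ is a linear
combination of $e_{i\ell},\dots,e_{i,\ell+3}$, depends smoothly on
$(\gamma,\gamma')$, and is not in the span of $e_{i\ell}$ and $e_{i,\ell+1}$.
\end{lemma}

\begin{proof}
The roots of $\He_\ell$ are real and simple. At a root $x$ we have
$\He_{\ell+1}(x)=-\He_\ell'(x)$ and $\He_{\ell+2}(x)=x\He_{\ell+1}(x)$. Thus
$\He_{\ell+1}$ is negative at the largest root and positive at the second
largest, which is nonzero when $\ell\ge5$. Unless $\ell=3$ and $\gamma'>0$, we
can therefore fix a root $x\ne0$ at which $\He_{\ell+1}$ has the sign of
$\gamma'$. Put
\[
c=\frac{(\ell+1)!\,\gamma'}{\He_{\ell+1}(x)}>0,\qquad
y=\frac{\ell!\,\gamma}{c\,\He_\ell'(x)},\qquad
z_\tau=(\tau x+\tau^2y,-\tau^2),\qquad c_\tau=c\,\tau^{-\ell-1}.
\]
In \eqref{eq:taylor}, the coefficient of $e_{il}$ becomes
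$c\,\tau^{l-\ell-1}\He_l(x+\tau y)/l!$. For $l\ge\ell$ this is a polynomial in
$\tau$. Its constant term is $\gamma$ for $l=\ell$ and $\gamma'$ for
$l=\ell+1$. For $l=\ell+2$ it has a simple zero at $\tau=0$, and for larger $l$
it is $O(\tau^2)$. This gives the claim.

If $\ell=3$ and $\gamma'>0$, take $y=\gamma/(4\gamma')$, $z_\tau=(\tau y,\tau)$
and $c_\tau=8\gamma'\tau^{-2}$. Expand in $\tau$, using the operator
$P=y\partial_\mu+\frac12\partial_\mu^2$. Modulo $e_{i0},e_{i1},e_{i2}$, the
leading term is $4\gamma'P^2g_{\theta_i^*}\equiv\gamma e_{i3}+\gamma'e_{i4}$.
The next term is $\tau w$ with $w=\frac43\gamma'P^3g_{\theta_i^*}$, whose
coefficient of $e_{i6}$ is nonzero.
\end{proof}

\subsection{The univariate limit}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
\step{Step 1: An inverse inequality.}
Write $G=\sum_{j\le k}w_j\delta_{\xi_j}$, allowing zero weights, and put
$z_j=\xi_j-\theta_i^*$ when $\xi_j\in V_i$. Define
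\[
b_{il}(G)=\sum_{\xi_j\in V_i}w_jA_l(z_j)-\pi_i^*\mathbf 1_{\{l=0\}},\qquad
\Delta(G)=\sum_i\sum_{l\le N}|b_{il}(G)| .
\]
Apply Lemma~\ref{lem:positive} in each cell to the nonzero $z_j$, after
rescaling. Since $\Theta$ is bounded,
\begin{equation}\label{eq:highmoment}
\sum_jw_j[z_j]^N\le K\Delta(G).
\end{equation}
Together with \eqref{eq:taylor}, this gives $h_G\in K\Delta(G)\cK$.

Consider any $G_m$ and $t_m>0$ with $\Delta(G_m)=O(t_m)$. Pass to a subsequence
along which every atom converges, and let $I_i$ be the set of labels that
converge to $\theta_i^*$. By \eqref{eq:highmoment}, the labels outside
$\bigcup_iI_i$ have weights $O(t_m)$, and
$\sum_{j\in I_i}w_j[z_j]^{N+1}=o(t_m)$. Along a further subsequence, therefore,
\begin{equation}\label{eq:sublimit}
\frac{h_{G_m}}{t_m}\to\sum_i\sum_{l\le N}\gamma_{il}e_{il}+\int g_\theta\,d\nu,
\qquad
\gamma_{il}=\lim\frac1{t_m}\Big\{\sum_{j\in I_i}w_jA_l(z_j)
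-\pi_i^*\mathbf 1_{\{l=0\}}\Big\},
\end{equation}
where $\nu$ is the limit of the other atoms with their weights divided by
$t_m$. If the limit function is zero, linear independence gives $\gamma=0$ and
$\nu=0$, so $\Delta(G_m)=o(t_m)$. Taking $t_m=\Delta(G_m)$ shows that
$\Delta(G)\le K\|h_G\|_*$ on $\cO_k$. This proves (G1).

\step{Step 2: The degree bound.}
Let $(G_m,t_m)$ attain $h$. Then \eqref{eq:sublimit} applies, with
$M_i:=|I_i|\ge1$ and $q+\sum_iM_i\le k$. We show that $\gamma_{il}=0$ for
$l>2M_i$ by shifting variances and counting sign changes, as \citet{ZZ} do for
exact moment matching.

A nontrivial linear combination of $a$ normal densities with distinct variances
has at most $2(a-1)$ zeros \citep[Proposition 7]{KMV}. By perturbation, any
combination of $a$ normal densities has at most $2(a-1)$ sign changes, and so
does any pointwise limit of such combinations. For fixed $\sigma>0$, the
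expansion at $(0,\sigma^2)$ gives
\[
\frac1{t_m}\Big\{\sum_{j\in I_i}w_jf_{(0,\sigma^2)+z_j}(x)
-\pi_i^*f_{(0,\sigma^2)}(x)\Big\}
\to f_{(0,\sigma^2)}(x)\sum_{l\le N}\gamma_{il}\,\sigma^{-l}\He_l(x/\sigma).
\]
The limit has at most $2M_i$ sign changes. If $l$ is the largest index with
$\gamma_{il}\ne0$, then for small $\sigma$ it has at least $l$, because $\He_l$
has $l$ simple real roots. So $l\le2M_i$, and $h$ has the form
\eqref{eq:scaleform}. Since every element of $\cT_k$ is attained, every element
of $\cC_k$ has this form.

\step{Step 3: The converse.}
When all $M_i=1$, the heat equation shows that \eqref{eq:scaleform} lies in
$\cR_k$. Suppose $M_i\ge2$ and $\gamma_{i,2M_i}\ne0$.
Lemma~\ref{lem:release}, with $\ell=2M_i-1$, expresses the function as a limit
of functions \eqref{eq:scaleform} with $(M_i,q)$ replaced by $(M_i-1,q+1)$. The
case $\gamma_{i,2M_i}=0$ follows by taking a limit. By induction on
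$\sum_iM_i$, every function \eqref{eq:scaleform} lies in $\cC_k$. This proves
(G2), and Lemma~\ref{lem:density} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
\step{Step 1: The selected direction.}
Write $\widetilde H$ in the form \eqref{eq:scaleform}, increasing $M_1$ if
necessary so that $q+\sum_iM_i=k$. Fix these integers. By \eqref{eq:opt}, the
unknowns $\gamma_{il}$ and $(c_j,x_j)$ satisfy the square system consisting of
\eqref{eq:block} and $L(e_{il})=0$ for $0\le l\le2M_i$. Its arguments are
linearly independent, since
$\nabla g_\theta=(\partial_\mu g_\theta,\frac12\partial_\mu^2g_\theta)$.

Suppose some $M_i\ge2$. If $\gamma_{i,2M_i}=0$, there is one unknown fewer.
Otherwise, Lemma~\ref{lem:release} shows that
$\widetilde H+\tau w+\tau^2R_\tau\in\cC_k$ for small $\tau$ of both signs. Then
\eqref{eq:opt} gives the additional equation $L(w)=0$, and $w$ is linearly
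independent of the other arguments. By Lemma~\ref{lem:count}, both cases have
probability zero. So almost surely all $M_i=1$ and $q=k-p$.

\step{Step 2: The estimator.}
By Skorokhod's representation, it suffices to consider a deterministic sequence
$(G_m,t_m)$ that attains a direction \eqref{eq:regular} with $q=k-p$. By linear
independence, every subsequential limit \eqref{eq:sublimit} has the same
coefficients. So $k-p$ labels converge to the distinct points $\eta_j$, and
exactly one label remains for each true atom. The former have weights
$t_mc_j+o(t_m)$. For the label at $\theta_i^*$, with weight $w$ and
displacement $(a,b)$,
\[
\frac1{t_m}\big(w-\pi_i^*,\ wa,\ w(a^2+b)\big)\to
(\gamma_{i0},\gamma_{i1},2\gamma_{i2})=(\alpha_i,\beta_i^\top).
\]
Hence $(a,b)^\top/t_m\to\beta_i/\pi_i^*$. This gives conclusion (i) and the
number of atoms. Conclusion (ii) follows from Lemma~\ref{lem:transport},
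exactly as in Appendix~\ref{app:limits}.
\end{proof}

\subsection{The three-dimensional counterexample}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
All derivatives of $g_\theta$ again have square-integrable envelopes. Define
$\cK$ with $s=4$, and let $h_0(x)=x_1x_2x_3$, so that $\|h_0\|_*=1$. Let
$G_\tau$ be uniform on the four points $(\tau\epsilon,1-\tau^2)$ with
$\epsilon\in\{\pm1\}^3$ and $\epsilon_1\epsilon_2\epsilon_3=1$. Taylor's
formula and the heat equation give $h_{G_\tau}-\tau^3h_0\in K\tau^4\cK$. Thus
$h_0$ is attainable.

\step{Step 1: $h_0$ is not a limit of regular directions.}
If $Y$ is a homogeneous harmonic polynomial of degree two or three, then
$\langle Y,g_{(\mu,v)}\rangle_*=Y(\mu)$. A sequence in $\cR_4$ converging to
$h_0$ would therefore give weights $c_j\ge0$ and bounded means $\mu_j$ with
\[
\sum_{j=1}^3c_jY(\mu_j)\to\langle Y,h_0\rangle_*\qquad\text{for all such }Y.
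\]
Let $U$ be the matrix with columns $u_j=\sqrt{c_j}\,\mu_j$. Quadratic $Y$ are
orthogonal to $h_0$, so $UU^\top=\lambda I+o(1)$, where $\lambda\ge0$ may vary
along the sequence. The singular value decomposition gives orthogonal matrices
$O$, with columns $o_j$, such that
$\|U-\sqrt\lambda\,O\|\,(\|U\|+\sqrt\lambda)\to0$. For cubic $Y$, the function
$Y(u)/\|u\|$, extended by zero at the origin, has gradient $O(\|u\|)$. Hence,
uniformly over bounded sets of cubics,
\[
c_jY(\mu_j)=\|\mu_j\|\,\frac{Y(u_j)}{\|u_j\|}=\lambda\|\mu_j\|\,Y(o_j)+o(1).
\]
Pass to a subsequence along which $O$ converges. A harmonic cubic that vanishes
on the limiting frame can be rotated slightly to vanish on the current frame,
so it is orthogonal to $h_0$. Since $h_0$ is itself a harmonic cubic, it is a
combination of the zonal harmonics of the limiting frame. In the coordinates
$y$ of that frame,
\[
h_0=\sum_{j=1}^3a_j\big(5y_j^3-3y_j\|y\|^2\big).
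\]
The squared Frobenius norm of the Hessian of $h_0$ is $2\|y\|^2$. For the right
side, the coefficient of $y_jy_l$ in this quantity is $-72a_ja_l$ when
$j\ne l$. So at most one $a_j$, say $a_1$, is nonzero. The quantity then equals
$72a_1^2(3y_1^2+y_2^2+y_3^2)$, a contradiction.

Put $\cR^0=\cR_4\cap\cT_4$. As $\cR^0$ is a cone whose closure misses $h_0$,
\[
\varrho:=\sup\{\langle h_0,h\rangle_*:h\in\cR^0,\ \|h\|_*\le1\}<1 .
\]

\step{Step 2: Tightness is impossible.}
Suppose $\sqrt n\,W_1(\widehat G_n,G_*)$ is tight. Since
$h_G\in KW_1(G,G_*)\cK$, the function $\widehat h_n$ lies in an $O_P(1)$
multiple of $\cK$. Let $(\GG,H')$ be a subsequential weak limit of
$(\GG_n,\widehat h_n)$. The heaviest fitted atom has weight at least $1/4$, so
it is within $O_P(n^{-1/2})$ of the true atom. Linearizing its kernel changes
$\widehat h_n$ by $O_P(n^{-1/2})$, and produces an element of $\cR^0$ in an
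$O_P(1)$ multiple of $\cK$. Almost surely, then, $H'$ lies in the closure of
$\cR^0\cap M\cK$ for some integer $M$. By continuity of $Q$ on $M\cK$,
\[
Q(H')\le\tfrac12\Gamma_0^2,\qquad
\Gamma_0:=\sup\{\WW(h):h\in\cR^0,\ \|h\|_*\le1\}.
\]
The same continuity shows that $\Gamma_0$ is a supremum over a fixed countable
set.

The comparison in Step 3 of the proof of Lemma~\ref{lem:density} gives
$Q(H')\ge Q(h)$ for all $h\in\cR^0$ and for all positive multiples of $h_0$.
Hence, almost surely, $\Gamma_0<\infty$ and $\WW(h_0)\le\Gamma_0$. By the
Cameron--Martin theorem, the last inequality remains almost surely true when
$\WW$ is replaced by $\WW+a\langle h_0,\cdot\rangle_*$. Thus
$\WW(h_0)+a\le\Gamma_0+a\varrho$ almost surely for every positive integer $a$.
This contradicts $\varrho<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Aza\"is and Wschebor(2009)]{AW}
J.-M. Aza\"is and M. Wschebor.
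\emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem[Chen(1995)]{Chen}
J. Chen. Optimal rate of convergence for finite mixture models.
\emph{Ann. Statist.} 23:221--233, 1995.

\bibitem[Dacunha-Castelle and Gassiat(1999)]{DG}
D. Dacunha-Castelle and E. Gassiat. Testing the order of a model using locally
conic parametrization: population mixtures and stationary ARMA processes.
\emph{Ann. Statist.} 27:1178--1209, 1999.

\bibitem[Gassiat(2002)]{Gassiat}
E. Gassiat. Likelihood ratio inequalities with applications to various
mixtures. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38:897--906, 2002.

\bibitem[Han et~al.(2026)]{HSW}
Y. Han, Y. Shen and Y. Wu. Self-regularization and structural adaptation of
NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566, 2026.

\bibitem[Heinrich and Kahn(2018)]{HK}
P. Heinrich and J. Kahn. Strong identifiability and optimal minimax rates for
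finite mixture estimation. \emph{Ann. Statist.} 46:2844--2870, 2018.

\bibitem[Ho and Nguyen(2016a)]{HNa}
N. Ho and X. Nguyen. On strong identifiability and convergence rates of
parameter estimation in finite mixtures. \emph{Electron. J. Stat.}
10:271--307, 2016.

\bibitem[Ho and Nguyen(2016b)]{HNb}
N. Ho and X. Nguyen. Convergence rates of parameter estimation for some weakly
identifiable finite mixtures. \emph{Ann. Statist.} 44:2726--2755, 2016.

\bibitem[Jiang(2026)]{Jiang}
H. Jiang. Polylogarithmic sparsity of randomly reweighted NPMLEs for Gaussian
mixtures. arXiv:2610.01088, 2026.

\bibitem[Kalai et~al.(2010)]{KMV}
A.~T. Kalai, A. Moitra and G. Valiant. Efficiently learning mixtures of two
Gaussians. In \emph{Proc. 42nd ACM Symposium on Theory of Computing},
553--562, 2010.

\bibitem[Kasahara and Shimotsu(2019)]{KS}
H. Kasahara and K. Shimotsu. Testing the order of multivariate normal mixture
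models. arXiv:1902.02920, 2019.

\bibitem[Kim and Pollard(1990)]{KP}
J. Kim and D. Pollard. Cube root asymptotics. \emph{Ann. Statist.}
18:191--219, 1990.

\bibitem[Le et~al.(2026)]{LPRH}
D. Le, T. Pham, A. Rinaldo and N. Ho. Weak limits of parameter estimation in
strongly identifiable mixture models. arXiv:2610.25857, 2026.

\bibitem[Lindsay(1983)]{Lindsay}
B.~G. Lindsay. The geometry of mixture likelihoods: a general theory.
\emph{Ann. Statist.} 11:86--94, 1983.

\bibitem[Liu and Shao(2003)]{LS}
X. Liu and Y. Shao. Asymptotics for likelihood ratio tests under loss of
identifiability. \emph{Ann. Statist.} 31:807--832, 2003.

\bibitem[Meyer and Woodroofe(2000)]{MW}
M. Meyer and M. Woodroofe. On the degrees of freedom in shape-restricted
regression. \emph{Ann. Statist.} 28:1083--1104, 2000.

\bibitem[Nguyen(2013)]{Nguyen}
X. Nguyen. Convergence of latent mixing measures in finite and infinite mixture
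models. \emph{Ann. Statist.} 41:370--400, 2013.

\bibitem[Pham et~al.(2026)]{PLH}
T.~M. Pham, D. Le and N. Ho. Weak limits and phase transitions in variational
inference for mixture models. arXiv:2612.16309, 2026.

\bibitem[Rousseau and Mengersen(2011)]{RM}
J. Rousseau and K. Mengersen. Asymptotic behaviour of the posterior
distribution in overfitted mixture models. \emph{J. R. Stat. Soc. B}
73:689--710, 2011.

\bibitem[Szeg\H{o}(1975)]{Szego}
G. Szeg\H{o}. \emph{Orthogonal Polynomials}, 4th edition. American Mathematical
Society, 1975.

\bibitem[van der Vaart and Wellner(1996)]{VW}
A.~W. van der Vaart and J.~A. Wellner.
\emph{Weak Convergence and Empirical Processes}. Springer, 1996.

\bibitem[Zhang and Volgushev(2026)]{ZV}
Yan Zhang and S. Volgushev. Adaptivity of the NPMLE to finitely discrete mixing
distributions in Gaussian/Poisson mixtures. arXiv:2604.12087, 2026.

\bibitem[Zhang and Zhang(2026)]{ZZ}
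Yuyang Zhang and Q. Zhang. Solving the Ho--Nguyen conjecture for Gaussian
mixtures: applications to mixtures of experts. arXiv:2610.27265, 2026.

\end{thebibliography}
\end{document}
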